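\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rc}{\mathrm{c}}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\ev}{ev}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{Setup}

\title{Orders of Dehn twists and nodal degenerations}
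\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in each odd complex dimension $d \ge 3$ every positive integer $n$ is the order of a Dehn twist in the symplectic mapping class group of a rational projective manifold. The twist has the same order up to smooth isotopy and up to homotopy, and for $n \le (d+1)/2$ the manifold is Fano with a monotone symplectic form. We also show that all orders, finite or infinite, occur on rational threefolds without odd cohomology, and that the orders $1$, $2$, $3$, and $4$ occur on Fano threefolds.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Dehn twists and their orders}

A parameterized Lagrangian sphere $L$ in a symplectic manifold $(X,\omega)$ of real dimension $2d$ determines a class
\[
\tau_L \in \pi_0\Symp(X,\omega),
\]
the {\sf Dehn twist} along $L$. If $L$ is the vanishing cycle of a degeneration of $X$ to a variety with one node, then $\tau_L$ is the monodromy of the degeneration, see \cite{Arn,Sei03}.

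In many situations $\tau_L$ is known to have infinite order. This holds
\begin{itemize}
\item if $d$ is odd and $[L] \ne 0$ in $\rH_d(X,\QQ)$, by the Picard--Lefschetz formula;
\item if $X$ is a simply connected Calabi--Yau manifold, by a grading argument \cite{Sei00};
\item if $X$ is a Liouville domain and isotopies are compactly supported \cite{BGZ};
\item for vanishing cycles in many even-dimensional hypersurfaces \cite{Ton}.
\end{itemize}
In the opposite direction, twists of order $2$ exist on some surfaces, for instance on $\PP^1 \times \PP^1$, see \cite{Sei08}. Up to smooth isotopy, the model twist on $T^*S^d$ has order $2$, $4$, or $8$ when $d$ is even, and infinite order when $d$ is odd, see \cite{KRW}. These results leave the following problem open.

\begin{problem}
\label{prob}
Given $d$, determine the possible orders of Dehn twists on closed symplectic manifolds of real dimension $2d$.
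\end{problem}

For $d = 1$ the answer is $1$ or $\infty$. For odd $d \ge 3$ the problem concerns spheres that vanish in rational homology, and any relation $\tau_L^n = 1$ must come from the global geometry of $X$. In these dimensions we know of no example in the literature with finite order greater than $1$.

\subsection{Main results}

We solve Problem~\ref{prob} for all odd $d \ge 3$, by showing that there is no restriction on the order.

\begin{theorem}
\label{thm:main}
Let $d \ge 3$ be odd and let $n \ge 1$. There exist a smooth projective rational variety $X$ of dimension $d$, a K\"ahler form $\omega$ on $X$, and a null-homologous Lagrangian sphere $L \subset X$ such that the following conditions on an integer $k$ are equivalent:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\tau_L^k$ is symplectically isotopic to the identity;
\item $\tau_L^k$ is homotopic to the identity;
\item $n$ divides $k$.
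\end{enumerate}
If $n \le (d+1)/2$, one can take $X$ to be Fano and $[\omega] = \rc_1(X)$.
\end{theorem}

For $d = 3$ the variety $X$ is the blowup of $\PP^3$ along a plane curve of degree $n$ and a disjoint line. Using holomorphic spheres we can also treat other curves.

\begin{theorem}
\label{thm:threefolds}
Let $C \subset \PP^3$ be a smooth curve, which is either
\begin{enumerate}[label=\textup{(\roman*)}]
\item connected of degree $n$, or
\item a union of three disjoint lines.
\end{enumerate}
The blowup $X$ of $\PP^3$ along $C$ and a suitable disjoint line has a K\"ahler form $\omega$ and a null-homologous Lagrangian sphere $L$ such that the order of $\tau_L$ in $\pi_0\Symp(X,\omega)$ is $n$ in case \textup{(i)} and is infinite in case \textup{(ii)}.
\end{theorem}

\begin{corollary}
\label{cor:fano}
Every element of $\{1,2,3,\dots,\infty\}$ is the order of a Dehn twist on a smooth projective rational threefold with $\rH^3(X,\ZZ) = 0$. Dehn twists of orders $1$, $2$, $3$, and $4$ exist on Fano threefolds with $[\omega] = \rc_1(X)$.
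\end{corollary}

The four Fano threefolds are listed in the following table.
\[
\begin{array}{|c|c|c|c|c|}
\hline
C & \text{line} & \text{conic} & \text{twisted cubic} & \text{elliptic quartic} \\
\hline
\text{Mori--Mukai family} & \text{3-25} & \text{3-18} & \text{3-12} & \text{3-6} \\
\hline
\text{order of } \tau_L & 1 & 2 & 3 & 4 \\
\hline
\end{array}
\]

We do not address Problem~\ref{prob} for even $d$, and we do not determine the orders up to smooth isotopy in Theorem~\ref{thm:threefolds}.

\subsection{A sketch of the proof}

Take $d = 3$. Fix a curve $C \subset \PP^3$ of degree $n$ and let a line vary in the plane of lines through a general point. Blowing up the curve and the line gives a family of threefolds over $\PP^2$. A node appears when the line meets $C$, so the discriminant is a plane curve of degree $n$. Its complement has fundamental group $\ZZ/n$, and therefore $\tau_L^n = 1$.

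To bound the order from below, we use the two exceptional divisors. They are disjoint in the smooth fibers, but in the total space of a degeneration they meet along a compact surface through the node, with self-intersection $1$. If $\tau_L^k$ is trivial, a family over a disc with $k$ nodes can be closed up to a family over $S^2$. In the closed family we compute the square of the product of the two divisor classes in two ways. Localization at the nodes gives $k$, while the relations in the cohomology ring give a multiple of $n$. For plane curves these relations are topological. For other curves one more relation is needed, and it comes from a moduli space of holomorphic spheres.

Several of the tools are borrowed. Intersection numbers on a coboundary of a mapping torus are used as invariants of mapping classes by Kreck and Su \cite{KrSu}, and our computation resembles a mod $n$ version of the Bianchi--Massey tensor of Crowley and Nordstr\"om \cite{CN}. Holomorphic curves in families are a standard means of detecting symplectomorphisms, see \cite{LO}; Rubin-Blaier \cite{RB} applies them to a blowup of $\PP^3$ along a curve. In higher dimensions we replace $\Bl_C(\PP^3)$ by the hypersurface given by the Cayley trick. The fact that extra linear equations make this hypersurface Fano is taken from \cite{KKLL}.

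\subsubsection*{Structure of the paper}
In \S\ref{sec:family} we construct the family and bound the order from above. In \S\ref{sec:closing} we construct the closed family over $S^2$ and prove Theorem~\ref{thm:main}. In \S\ref{sec:threefolds} we prove Theorem~\ref{thm:threefolds} and Corollary~\ref{cor:fano}.

\subsubsection*{Conventions}
Varieties are complex, and cohomology has integer coefficients unless stated otherwise. A cohomology class and its pullbacks are denoted by the same letter. The Dehn twist along a vanishing cycle is taken with respect to the parameterization given by the Lefschetz thimble.

\section{The family}
\label{sec:family}

Let $d = 2r+1$ with $r \ge 1$. Consider $\PP^{r+2}$ with coordinates $x_0,x_1,x_2,y_1,\dots,y_r$ and hyperplane class $h$, and the linear projection
\[
x = (x_0:x_1:x_2) \colon \PP^{r+2} \dashrightarrow \PP^2.
\]

\begin{setup}
\label{setup}
We fix a smooth curve $C \subset \PP^{r+2}$ of degree $n$ and a morphism $\pi \colon M \to \PP^{r+2}$ of one of the following three types.
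\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{it:a}
The number $r$ is arbitrary and $C = \{f(x) = y_1 = \dots = y_r = 0\}$ is a smooth plane curve. Put $\cE = \cO(n) \oplus \cO(1)^{\oplus r}$. Let $P \to \PP^{r+2}$ be the bundle of one-dimensional quotients of $\cE$, with tautological quotient $\cO(\xi)$, and let
\[
M = \{\alpha_0 f + \alpha_1y_1 + \dots + \alpha_ry_r = 0\} \subset P
\]
be the divisor of class $\xi$ defined by the section $(f,y_1,\dots,y_r)$ of $\cE$.
\item\label{it:b}
We have $r = 1$, the curve $C$ is connected, and $M = \Bl_C(\PP^3)$.
\item\label{it:c}
We have $r = 1$, the curve $C = C_2 \sqcup C_3 \sqcup C_4$ consists of three lines, and $M = \Bl_C(\PP^3)$.
\end{enumerate}
In the last two cases the center of the projection $x$ is chosen to be general. Thus in all cases $C$ is disjoint from the center, and $x$ maps $C$ birationally onto a curve $\Gamma \subset \PP^2$ of degree $n$ with at most nodes.
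\end{setup}

In all cases $M$ is a smooth projective rational variety of dimension $d$. The morphism $\pi$ is a $\PP^{r-1}$-bundle over the complement of $C$, while
\[
Z = \pi^{-1}(C)
\]
is a $\PP^r$-bundle over $C$ and has codimension $r$ in $M$. We write $z \in \rH^{2r}(M)$ for its class. In case~\ref{it:a} there is an exact sequence
\begin{equation}
\label{eq:normal}
0 \to \cN_{Z/M} \to \pi^*\cE|_Z \to \cO_Z(\xi) \to 0.
\end{equation}
So $\cN_{Z/M}$ restricts to $\Omega_{\PP^r}(1)$ on the fibers of $Z \to C$. This is true in the other two cases as well. Since $z|_Z = \rc_r(\cN_{Z/M})$, we have
\begin{equation}
\label{eq:hz}
\int_{\PP^r} z = (-1)^r,
\qquad\text{and}\qquad
hz = n\,[\PP^r] \in \rH^{2r+2}(M) \quad \text{if $C$ is connected}.
\end{equation}

For $p \in \PP^2$ let $\Lambda_p \subset \PP^{r+2}$ be the closure of $x^{-1}(p)$, a linear subspace of codimension~$2$. Let $\check\PP^2$ be the plane of linear forms $\ell$ in $x_0,x_1,x_2$, with hyperplane class $\eta$, and define
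\begin{equation}
\label{eq:xp}
X_p = \{(m,\ell) \in M \times \check\PP^2 \mid \ell(p) = 0,\ \ell(\pi(m)) = 0\}.
\end{equation}
If $p \notin \Gamma$ then $\Lambda_p \cap C = \varnothing$, and $X_p$ is the blowup of $M$ along the smooth subvariety $\pi^{-1}(\Lambda_p)$. The class of its exceptional divisor is
\[
\delta = h - \eta.
\]
The varieties $X_p$ form a smooth projective family over $\PP^2 \setminus \Gamma$.

Next, choose a smooth point $p_0 \in \Gamma$, lying on the image of $C_2$ in case~\ref{it:c}. Choose the coordinates so that $p_0 = (0:0:1)$ and the tangent line to $\Gamma$ at $p_0$ is $\{x_0 = 0\}$. Put $p_t = (t:0:1)$. After rescaling $x_0$ we may assume that $p_t \notin \Gamma$ for all $t \ne 0$ in the closed unit disc $\Delta$. The varieties $X_{p_t}$ are the fibers of
\begin{equation}
\label{eq:u}
U = \{\beta_0(x_0 - tx_2) + \beta_1x_1 = 0\} \subset M \times \Delta \times \PP^1
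\end{equation}
over $\Delta$. We denote by $X$ the fiber over $t = 1$. The class $\eta$ on $U$ is pulled back from $\PP^1$, so
\begin{equation}
\label{eq:eta}
\eta^2 = 0 \in \rH^4(U).
\end{equation}

\begin{lemma}
\label{lem:node}
Assume Setup~\textup{\ref{setup}}.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The space $U$ is smooth. The map $U \to \Delta$ has exactly one critical point, which is nondegenerate and lies over $0$.
\item The class $\delta z \in \rH^{d+1}(U)$ is represented by a submanifold $\Pi \cong \PP^r \times \PP^1$ contained in the central fiber. In particular, $\delta z|_X = 0$. Moreover,
\begin{equation}
\label{eq:pi}
\int_\Pi \delta z = (-1)^{r+1}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I = \{x_0 - tx_2 = x_1 = 0\} \subset M \times \Delta$. Away from $Z \times \Delta$ it is smooth over $\Delta$ of codimension $2$, because $\pi$ is smooth away from $Z$. It meets $Z \times \Delta$ along $\pi^{-1}(c_0) \times \{0\} \cong \PP^r$, where $c_0 \in C$ is the unique point over $p_0$.

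In the chart $x_2 = 1$ the curve $\Gamma$ is given near $p_0$ by $x_0 = \gamma(x_1)$, where $\gamma(0) = \gamma'(0) = 0$. Put $u = x_0 - \gamma(x_1)$. The map $C \to \Gamma$ is an isomorphism near $c_0$. Hence, after subtracting from each $y_i$ a holomorphic function of $x_1$, the curve $C$ is locally given by $u = y_1 = \dots = y_r = 0$. Over a neighborhood of $c_0$ the space $U$ then has equations
\begin{equation}
\label{eq:local}
\alpha_0u + \sum_{i=1}^r \alpha_iy_i = 0,
\qquad
\beta_0\big(u + \gamma(x_1) - t\big) + \beta_1x_1 = 0,
\end{equation}
where $\alpha \in \PP^r$ and $\beta \in \PP^1$.

The equations of $I$ restrict to $\gamma(x_1) - t$ and $x_1$ on $Z \times \Delta$, and these functions have independent differentials. So $I$ is smooth and transverse to $Z \times \Delta$, and $U = \Bl_I(M \times \Delta)$ is smooth. Let $\cD \subset U$ be the exceptional divisor and let $\cZ \subset U$ be the preimage of $Z$. Their classes are $\delta$ and $z$. By transversality $\cZ$ is the blowup of $Z \times \Delta$ along $\PP^r$, and $\cD$ meets $\cZ$ transversely along the exceptional divisor $\Pi = \PP^r \times \PP^1$ of this blowup. Since $\delta|_\Pi = -\eta$, equality \eqref{eq:pi} follows from \eqref{eq:hz}. This proves (ii).

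All critical points of $U \to \Delta$ lie on $\Pi$. At a point of $\Pi$ the differentials of the equations \eqref{eq:local}, with $t$ held fixed, are
\[
\alpha_0\,du + \sum \alpha_i\,dy_i
\qquad\text{and}\qquad
\beta_0\,du + \beta_1\,dx_1.
\]
They are linearly dependent only at the point $\alpha_1 = \dots = \alpha_r = \beta_1 = 0$. Near this point we set $\alpha_0 = \beta_0 = 1$. Then $\alpha_i, y_i, \beta_1, x_1$ are local coordinates on $U$, and
\[
t = -\sum \alpha_iy_i + \beta_1x_1 + \gamma(x_1).
\]
The Hessian of this function is nondegenerate, which proves (i).
\end{proof}

Fix a K\"ahler form $\Omega$ on $M \times \check\PP^2$ and put $\omega = \Omega|_X$. Parallel transport with respect to $\Omega$ along the segment $[0,1]$ defines the vanishing cycle
\[
L \subset X,
\]
a Lagrangian sphere. By the symplectic Picard--Lefschetz theorem (\cite{Arn}, \cite[\S1]{Sei03}), parallel transport along $\partial\Delta$ is symplectically isotopic to $\tau_L$.

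\begin{lemma}
\label{lem:null}
We have $[L] = 0$ in $\rH_d(X)$.
\end{lemma}

\begin{proof}
The group $\rH_{d+1}(U,X) \cong \ZZ$ is generated by the Lefschetz thimble, whose boundary is $L$. By Lemma~\ref{lem:node} the class $\delta z$ lifts to $\rH^{d+1}(U,X)$, and the lift takes the value $\pm1$ on the image of $[\Pi] \in \rH_{d+1}(U)$. So this image is a generator. It comes from an absolute class, hence its boundary is zero.
\end{proof}

\begin{remark}
For $d = 3$ the surface $\Pi$ is a Weil divisor on the central fiber that generates the local class group of the node. Homological triviality of the vanishing cycle in this situation is well known, see, for example, \cite[Appendix~A]{KS}.
\end{remark}

\begin{proposition}
\label{prop:upper}
In cases \textup{\ref{it:a}} and \textup{\ref{it:b}} of Setup~\textup{\ref{setup}} we have $\tau_L^n = 1$ in $\pi_0\Symp(X,\omega)$.
\end{proposition}

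\begin{proof}
The pullback of $\Omega$ to the total space of the family \eqref{eq:xp} over $\PP^2 \setminus \Gamma$ is closed and is symplectic on the fibers. Hence parallel transport defines a homomorphism
\[
\pi_1(\PP^2 \setminus \Gamma, p_1) \to \pi_0\Symp(X,\omega),
\]
whose image contains $\tau_L$. By the theorem of Fulton and Deligne \cite{Ful,Del}, the complement of a nodal plane curve has abelian fundamental group. As $\Gamma$ is irreducible of degree $n$, this group is $\rH_1(\PP^2 \setminus \Gamma) \cong \ZZ/n$.
\end{proof}

We will also need two facts about the cohomology of $X$.

\begin{lemma}
\label{lem:coh}
We have $\rH^i(X) = 0$ for all odd $i < d$. In case \textup{\ref{it:a}} we also have
\[
\int_X \theta z^2 \in n\ZZ \qquad\text{for every } \theta \in \rH^2(X).
\]
\end{lemma}

\begin{proof}
In cases \ref{it:b} and \ref{it:c} the only claim is $\rH^1(X) = 0$, which is clear. In case \ref{it:a} the class $\xi$ is ample, so $\rH^i(M) \cong \rH^i(P)$ for $i < d$ by the Lefschetz hyperplane theorem. The center of the blowup $X \to M$ is a projective bundle over $\Lambda_{p_1}$. Therefore $X$ has no odd cohomology in degrees less than $d$, and $\rH^2(X)$ is generated by $h$, $\xi$, and $\delta$.

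Now $\int_X hz^2 = (-1)^rn$ by \eqref{eq:hz}, and $\int_X \delta z^2 = 0$ by Lemma~\ref{lem:node}. Finally, \eqref{eq:normal} gives
\[
\int_X \xi z^2 = \int_Z \xi\,\rc_r(\cN_{Z/M}) = \int_Z \rc_{r+1}(\pi^*\cE|_Z) = 0,
\]
because $\pi^*\cE|_Z$ is pulled back from a curve and $r+1 \ge 2$.
\end{proof}

\section{Closing up the family}
\label{sec:closing}

Throughout this section we assume Setup~\ref{setup} and suppose that $\tau_L^k$ is homotopic to the identity for some $k \ge 1$.

Let $g \colon \Delta \to \Delta$ be a Blaschke product of degree $k$ with distinct zeros and with $g(1) = 1$. Let $W_0 \to \Delta$ be the pullback of $U \to \Delta$ along $g$. Since $g$ is unramified over $0$, the space $W_0$ is a compact complex manifold with boundary. It contains $k$ disjoint copies $\Pi_1,\dots,\Pi_k$ of $\Pi$, whose union represents $\delta z$.

The boundary $\partial W_0$ is the mapping torus of $\tau_L^k$. By our assumption there is a homotopy equivalence
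\[
\varphi \colon X \times S^1 \to \partial W_0
\]
over $S^1$ which is the identity on the fiber over $1$. Let $D$ be a disc with boundary $S^1$, and put
\[
W = W_0 \cup_\varphi (X \times D),
\qquad
K = \partial W_0 \cup_\varphi (X \times D) \subset W.
\]
The inclusion $X \subset K$ is a homotopy equivalence. In particular,
\[
\rH_{2d+2}(W) \cong \rH_{2d+2}(W,K) \cong \rH_{2d+2}(W_0,\partial W_0),
\]
so $W$ has a fundamental class. We denote evaluation on this class by $\int_W$.

With coefficients in $\ZZ$ or in $\ZZ/n$, consider the map
\[
\iota \colon \rH^{j-2}(X) \cong \rH^j(X \times D, X \times S^1) \cong \rH^j(W,W_0) \to \rH^j(W).
\]
Its image is the kernel of the restriction to $W_0$. For classes of even degree and the appropriate orientation of $D$, we have
\begin{equation}
\label{eq:projection}
\iota(\theta) \cdot w = \iota(\theta \cdot w|_X)
\qquad\text{and}\qquad
\int_W \iota(\theta) = \int_X \theta.
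\end{equation}
The first equality holds because the pullback of $w$ to $X \times D$ comes from $X$. The second holds because $\varphi$ has degree one.

The obstruction to extending a class of degree $j$ from $W_0$ to $W$ lies in $\rH^{j+1}(W,W_0) \cong \rH^{j-1}(X)$. So by Lemma~\ref{lem:coh} the classes $h$, $\delta$, and $z$ extend to $W$. We choose extensions, denote them by the same letters, and put $\eta = h - \delta$. By \eqref{eq:eta},
\begin{equation}
\label{eq:theta}
\eta^2 = \iota(\theta) \qquad\text{for some } \theta \in \rH^2(X).
\end{equation}

\begin{lemma}
\label{lem:localization}
Let $a \in \rH^{d+1}(W)$ be a class such that $a|_{W_0}$ is the image of a class $a_0 \in \rH^{d+1}(W_0,\partial W_0)$. Then
\[
\int_W a^2 = \int_{W_0} a_0 \cdot a|_{W_0}.
\]
In particular, $\int_W a^2 = (-1)^{r+1}k$ if $a|_{W_0} = \delta z$, and $\int_W a^2 = 0$ if $a|_{W_0} = 0$.
\end{lemma}

\begin{proof}
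The class $a$ vanishes on $\partial W_0$, hence on $X$, hence on $K$. So it is the image of a class $a_1 \in \rH^{d+1}(W,K) \cong \rH^{d+1}(W_0,\partial W_0)$. Both $a_0$ and $a_1$ map to $a|_{W_0}$, and $d+1$ is even. Therefore
\[
\int_W a^2 = \int_{W_0} a_1 \cdot a|_{W_0} = \int_{W_0} a_1 \cdot a_0 = \int_{W_0} a_0 \cdot a|_{W_0}.
\]
If $a|_{W_0} = \delta z$, we take for $a_0$ the Poincar\'e dual of $\Pi_1 \sqcup \dots \sqcup \Pi_k$ and apply \eqref{eq:pi}. If $a|_{W_0} = 0$, we take $a_0 = 0$.
\end{proof}

The following congruence is the main step in the proof of the lower bound.

\begin{proposition}
\label{prop:congruence}
If $C$ is connected, then for any choice of the extensions and of the class $\theta$ in \eqref{eq:theta} we have
\[
(-1)^{r+1}k \equiv \int_X \theta z^2 \pmod n.
\]
\end{proposition}

\begin{proof}
Consider the classes $a = \delta z$ and $b = hz$ in $\rH^{d+1}(W,\ZZ/n)$. By \eqref{eq:hz} the class $b$ vanishes on $W_0$, so it lies in the image of $\iota$. Both $a$ and $b$ vanish on $X$, so \eqref{eq:projection} gives $ab = b^2 = 0$. Hence
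\[
a^2 = (b-a)^2 = \eta^2z^2 = \iota(\theta z^2) \in \rH^{2d+2}(W,\ZZ/n).
\]
We integrate this equality over $W$ and use Lemma~\ref{lem:localization} and \eqref{eq:projection}.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
Take $(X,\omega,L)$ from case \ref{it:a} of Setup~\ref{setup}. The variety $X$ is rational, and $L$ is null-homologous by Lemma~\ref{lem:null}. If $n$ divides $k$, then $\tau_L^k$ is symplectically isotopic to the identity by Proposition~\ref{prop:upper}, and in particular homotopic to it. Conversely, suppose that $\tau_L^k$ is homotopic to the identity, where we may assume $k \ge 1$. Then $n$ divides $k$ by Proposition~\ref{prop:congruence} and Lemma~\ref{lem:coh}.

For the last claim, note that $X \subset P \times \PP^1$ is a complete intersection of divisors of classes $\xi$ and $h + \eta$, and that $\rc_1(P) = (3-n)h + (r+1)\xi$. By adjunction,
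\[
\rc_1(X) = (r+2-n)h + r(\xi - h) + \eta.
\]
The classes $h$ and $\xi - h$ are nef on $P$, because $\cE(-1)$ is globally generated, and their sum is ample. So for $n \le r+1 = (d+1)/2$ the right side is an ample class on $M \times \check\PP^2$, and we can choose $\Omega$ in this class.
\end{proof}

\section{Threefolds}
\label{sec:threefolds}

For a space curve $C$ the number $\int_X z^3 = 2 - 2g(C) - 4n$ need not be divisible by $n$. Proposition~\ref{prop:congruence} is then useful only if we know more about $\theta$. In this section we obtain the missing information from the symplectic structure.

Assume case \ref{it:b} or \ref{it:c} of Setup~\ref{setup}. Choose an integer $\mu$ such that $\mu h - z$ is ample on $M$, and choose $\Omega$ in the class $\mu h - z + \eta$. Then
\begin{equation}
\label{eq:omega}
[\omega] = (\mu+1)h - \delta - z.
\end{equation}
This class is integral, and the fibers of all exceptional divisors of $X \to \PP^3$ have area $1$.

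Suppose that $\tau_L^k = 1$ in $\pi_0\Symp(X,\omega)$ for some $k \ge 1$. Then the map $\varphi$ of \S\ref{sec:closing} can be chosen to be a diffeomorphism which is symplectic on each fiber. With this choice $W$ is a closed oriented $8$-manifold.

Each exceptional divisor $E \subset X$ extends to a smooth divisor $E_{W_0} \subset W_0$, namely the pullback of $\cD$ or of a component of $\cZ$. By the proof of Lemma~\ref{lem:node}, $\cD$ is a $\PP^1$-bundle over $I$, and $\cZ$ is a $\PP^1$-bundle over the blowup of $C \times \Delta$ at a point. Hence $E_{W_0}$ is a $\PP^1$-bundle over a compact complex surface with boundary. Let $A \in \rH_2(X)$ be the class of its fiber.

\begin{lemma}
\label{lem:spheres}
The class of $E_{W_0}$ extends to a class $e \in \rH^2(W)$ such that
\[
\int_W e\,w_1w_2w_3 = 0
\]
for all $w_1,w_2,w_3 \in \rH^2(W)$ that vanish on $A$.
\end{lemma}

\begin{proof}
The map $\varphi$ turns the complex structures of the fibers of $\partial W_0$ into a loop $J_s$, $s \in S^1$, of $\omega$-compatible complex structures on $X$. Since $h \cdot A = 0$, every $J_s$-holomorphic sphere of class $A$ is contracted in $\PP^3$. So these spheres are exactly the fibers of the exceptional divisor under consideration. Their normal bundle in $X$ is $\cO \oplus \cO(-1)$, hence they are regular \cite[Lemma~3.3.1]{MS}.

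The space of $\omega$-compatible almost complex structures is contractible, so the loop extends to a family $J_s$, $s \in D$. Let $\cM_D$ be the space of pairs consisting of a point $s \in D$ and an unparameterized $J_s$-holomorphic sphere of class $A$. By \eqref{eq:omega} the class $A$ has the least possible positive area. Therefore all these spheres are simple and no bubbling can occur. By parametric transversality and Gromov compactness \cite[Chapters~3--5]{MS}, for a generic extension $\cM_D$ is a compact oriented manifold of dimension
\[
\dim_{\mathbb R}X + 2\,\rc_1(X) \cdot A - 6 + \dim_{\mathbb R}D = 4.
\]
Its boundary is the part lying over $S^1$.

The universal curve over $\cM_D$ is an oriented $S^2$-bundle with an evaluation map to $X \times D$. The evaluation map followed by $\varphi$ identifies its boundary with the $S^2$-bundle $\partial E_{W_0}$. The orientations match, because the moduli space of regular spheres for an integrable structure carries the complex orientation. Gluing along the boundary, we obtain an oriented $S^2$-bundle $\cC \to \cM$ over a closed oriented $4$-manifold, together with a map $\ev \colon \cC \to W$.

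Let $e$ be the Poincar\'e dual of $\ev_*[\cC]$. Over the interior of $W_0$ this cycle coincides with $E_{W_0}$, so $e$ extends the class of $E_{W_0}$. If $w_i \cdot A = 0$, the Leray--Hirsch theorem shows that $\ev^*w_i$ is rationally a pullback from $\cM$. Since $\rH^6(\cM,\QQ) = 0$, we obtain
\[
\int_W e\,w_1w_2w_3 = \int_\cC \ev^*(w_1w_2w_3) = 0. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:threefolds}}]
In both cases $L$ is null-homologous by Lemma~\ref{lem:null}.

(i) We have $\tau_L^n = 1$ by Proposition~\ref{prop:upper}. Suppose that $\tau_L^k = 1$ with $k \ge 1$. Apply Lemma~\ref{lem:spheres} to the exceptional divisor over $C$, and use the resulting class $e$ as the extension of $z$. Since $\eta \cdot A = 0$, the lemma together with \eqref{eq:theta} and \eqref{eq:projection} gives
\[
0 = \int_W z\eta^3 = \int_X \theta\eta z = \int_X \theta hz = n\,(\theta \cdot A).
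\]
The group $\rH^2(X)$ has basis $h,\delta,z$, and only $z$ is nonzero on $A$. So $\theta$ is an integral combination of $h$ and $\delta$. As $\int_X hz^2 = -n$ and $\int_X \delta z^2 = 0$, Proposition~\ref{prop:congruence} shows that $n$ divides $k$.

(ii) Now $X$ is the blowup of $\PP^3$ along four disjoint lines $C_1 = \Lambda_{p_1}$, $C_2$, $C_3$, $C_4$. Suppose that $\tau_L^k = 1$ with $k \ge 1$. Let $A_i$ be the class of a fiber over $C_i$, and let $e_i \in \rH^2(W)$ be the corresponding class from Lemma~\ref{lem:spheres}. For $i \ne j$ put
\[
k_{ij} = \int_W e_i^2e_j^2.
\]
In $W_0$ the first two exceptional divisors meet along $\Pi_1 \sqcup \dots \sqcup \Pi_k$, and all other pairs are disjoint. So Lemma~\ref{lem:localization} gives
\begin{equation}
\label{eq:kij}
k_{12} = k, \qquad k_{34} = k_{14} = k_{32} = 0.
\end{equation}

Put $\eta_i = h - e_i$. On $W_0$ this class is pulled back from $\PP^1$, the pencil of planes through the $i$-th line. Hence $\eta_i^2 = \iota(\theta_i)$ for some $\theta_i \in \rH^2(X)$. For $j \ne i$ we have $\eta_i \cdot A_j = 0$, so Lemma~\ref{lem:spheres} gives
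\[
0 = \int_W e_j\eta_i^3 = \int_X \theta_i h e_j = \theta_i \cdot A_j.
\]
Therefore $\theta_i = c_ih + c_i'e_i$ for some integers $c_i$ and $c'_i$.

Multiply the equality $e_i^2 = 2he_i - h^2 + \iota(\theta_i)$ by $e_j^2$ and integrate over $W$. The classes $h$ and $e_j$ vanish on $A_i$, so $\int_W e_ihe_j^2 = 0$ by Lemma~\ref{lem:spheres}. Moreover, $\int_X \theta_ie_j^2 = -c_i$. Thus
\[
k_{ij} = -c_i - \int_W h^2e_j^2.
\]
The first term on the right depends only on $i$ and the second only on $j$. It follows that $k_{12} + k_{34} = k_{14} + k_{32}$, which contradicts \eqref{eq:kij}.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:fano}}]
For the first claim, apply Theorem~\ref{thm:threefolds} to a smooth rational curve of degree $n$, or to three disjoint lines. For the second, let $C$ be a line, a conic, a twisted cubic, or an elliptic quartic. Each of these curves is cut out by quadrics, so $3h - z$ is ample on $M$. We can therefore take $\mu = 3$, and then \eqref{eq:omega} becomes $[\omega] = 4h - \delta - z = \rc_1(X)$.
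\end{proof}

\end{document}
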